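\documentclass[10pt,reqno]{amsart}
\usepackage[margin=24mm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\Hi}{\mathcal H}
\newcommand{\D}{\mathcal D}
\newcommand{\Ob}{\mathcal O}
\newcommand{\Q}{\mathcal Q}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\wick}[1]{{:}#1{:}}

\title[Local S-matrices of the sine-Gordon model]{Local S-matrices of the sine-Gordon model\\ in the whole range $\beta^2<8\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The sine-Gordon interaction of the massless scalar field in two dimensional Minkowski space is studied beyond perturbation theory. Its local S-matrices are known to exist for $\beta^2<4\pi$, where normal ordering removes all divergences. We show that for every $\beta^2<8\pi$, and for smooth compactly supported coupling functions of arbitrary size, the ultraviolet regularized S-matrices converge strongly, after multiplication by a phase, to unitaries in the Hilbert space of the free field. The limits satisfy causal factorization, are Poincar\'e covariant up to phases, and have the renormalized perturbation series as asymptotic expansion. They therefore generate a Haag-Kastler net. The proof switches the interaction on smoothly at shorter and shorter time scales and bounds the generator of the resulting cocycle by the free Hamiltonian. It also yields a semibounded renormalized Hamiltonian for the model with a spatial cutoff.
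\end{abstract}

\maketitle

\section{Introduction}

In Bogoliubov's approach an interacting quantum field theory is described by its local S-matrices. These are the unitaries $S(g)$ which belong to coupling functions $g$ of compact support in spacetime. Their causal factorization property suffices to build the net of local algebras of the theory with constant coupling \cite{BF00,BF20}. As formal power series they are well understood \cite{EG,BF00}. As operators they are known in few cases, among them quadratic interactions \cite{BF21}, polynomial interactions in two dimensions \cite{Wreszinski}, and the sine-Gordon model with $\beta^2<4\pi$ \cite{BR,BFR}. In the self-interacting examples no renormalization beyond normal ordering is needed.

The sine-Gordon interaction $\wick{\cos\beta\phi}$, however, is superrenormalizable for all $\beta^2<8\pi$ \cite{Coleman}. A new divergence appears at each of the thresholds $\beta^2=8\pi(1-\frac1{2n})$, $n=1,2,\dots$. In Euclidean signature the model has a long history. The region below $4\pi$ was treated in \cite{Frohlich}, ultraviolet stability beyond it in \cite{BGN,NRS}, and the full range in finite volume and at small coupling in \cite{DH}. More recent results concern the free fermion point $4\pi$ \cite{BW}, the massive model in infinite volume below $6\pi$ \cite{GM}, and the stochastic dynamics in the full range \cite{CHS}. In Minkowski space, Bahns and Rejzner \cite{BR} proved convergence of the series for $S(g)$ when $\beta^2<4\pi$, and Bahns, Fredenhagen and Rejzner \cite{BFR} obtained from it the net of von Neumann algebras. To our knowledge the existence of the local S-matrices for $4\pi\le\beta^2<8\pi$ has remained open, and no construction of the model in real time was available above $6\pi$.

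Neither of the usual methods applies there. The estimates on the perturbation series rely on the local integrability of its kernels, which fails at $4\pi$. The Hamiltonian method fails as well. With $\alpha=\beta^2/4\pi$, the norm squared of $\int g\,\wick{e^{i\beta\phi}}\,\Omega$ is a multiple of
\[
\int_{p^0>|p^1|}(p^2)^{\alpha-1}|\hat g(p)|^2\,d^2p\ .
\]
Hence the interaction at a fixed time cannot be applied to the vacuum if $\beta^2\ge2\pi$. If $\beta^2\ge 6\pi$, even the first term of the Dyson series diverges when the interaction is switched on instantaneously.

A similar obstruction occurs for the Dirac field in a static electromagnetic potential. Brunetti, Fredenhagen and Pinamonti \cite{BFP} overcame it by means of the regularized interaction picture of Fredenhagen and Lindner \cite{FL}. The potential is switched on by a smooth function $h$ of time. The free and the interacting evolution then differ by a cocycle of S-matrices. Its generator is the interacting field averaged with $\dot h$, and it is an operator although the original interaction term is not. In \cite{BFP} this generator is controlled by a convergent Dyson series on the one-particle space.

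We use the same idea for a self-interacting field, where no such series is at hand, and we use it at all scales. If the switching takes a short time $L$, the generator is a sum of about $1/L$ interacting fields localized in cells of size $L$. After a dilation each of them is a field of the same model, with the coupling reduced by the factor $L^{2-\alpha}$. This sets up an induction on scales, and two observations make it close. At high energy the cells have to share the available energy, so the bound on their sum does not grow with their number. At low energy, perturbation theory of a fixed high order has a remainder which contracts.

The outcome is Theorem \ref{thm:main}: the unitaries $S(g)$ exist for all $\beta^2<8\pi$, thresholds included, and for all test functions $g$. Theorem \ref{thm:ham} gives the corresponding Hamiltonian with a spatial cutoff. We do not construct the vacuum state at constant coupling, and we make no statement on the particle spectrum.

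Several tools are taken from elsewhere. The finite orders are renormalized by the method of Epstein and Glaser \cite{EG,BF00}. Causality of the regularized model rests on an argument of Lieb and Robinson \cite{LR}. The localization of energy by diffeomorphisms is the device behind the energy inequalities of Flanagan \cite{Flanagan} and of Fewster and Hollands \cite{FH}. Treating finitely many orders explicitly and contracting the rest is the usual scheme of the Euclidean renormalization group, as in \cite{BGN,DH}.

Section \ref{se:model} introduces the regularized model and proves the additivity of energy bounds. Section \ref{se:pert} deals with perturbation theory. The induction on scales is carried out in Section \ref{se:RG}, and the cutoff is removed in Section \ref{se:limit}. Three technical estimates are proved in the Appendix.

\section{The regularized model}\label{se:model}
\subsection{The free field}
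Throughout, $\alpha=\beta^2/4\pi\in(0,2)$. The two-point function of the massless field is
\[
w(x)=-\frac1{4\pi}\sum_\pm\log\big(0+i(x^0\pm x^1)\big)\ ,\qquad w(j,j')=\iint j(x)w(x-y)j'(y)\ .
\]
We consider the Weyl operators $W(j)=e^{i\phi(j)}$ for real test functions $j$ with $\int j\in\beta\mathbb Z$. They satisfy $W(j)W(j')=e^{-i\Im w(j,j')}W(j+j')$. The vacuum expectation value of $W(j)$ is $e^{-w(j,j)/2}$ if $\int j=0$, and zero otherwise \cite{AMS}. The GNS space $\Hi$ is separable and is a direct sum of Fock spaces labeled by $\int j$. It carries unitary representations of the Poincar\'e group and of the dilations $D_\ell$. The Hamiltonian $H$ is positive, and $D_\ell HD_\ell^*=\ell H$. An operator is \emph{localized} in a region if it lies in the von Neumann algebra generated by the $W(j)$ with $j$ supported there. Normal ordering is defined by $\wick{W(j)}=e^{w(j,j)/2}W(j)$, so that
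\be\label{eq:wick}
\wick{W(j)}\,\wick{W(j')}=e^{-w(j,j')}\wick{W(j+j')}\ .
\ee

Let $\Lambda=1+H$ and $\|\psi\|_t=\|\Lambda^t\psi\|$. We write $\Hi^t$ for the corresponding Hilbert spaces, $\D$ for their intersection, and $\|X\|_{t\to u}$ for the norm of $X:\Hi^t\to\Hi^u$. Furthermore, $\Pi_E$ is the spectral projection for $\Lambda\le E$, $\Pi_E^\perp=1-\Pi_E$, and $\ad X=[H,X]$. The following standard lemma is proved in the Appendix.

\begin{lm}\label{lm:calculus}
Let $p,M\ge0$ and $t,u\in\R$. There are $l_0$ and $C$ such that every form $X$ on $\D$ with $\|\ad^lX\|_{p/2\to-p/2}\le1$ for $l\le l_0$ satisfies, for all $E\ge1$,
\[
\|X\|_{t+p\to t}\le C\ ,\qquad \|[\Lambda^u,X]\|_{t+p+u-1\to t}\le C\ ,\qquad \|\Pi_{2E}^\perp X\Pi_E\|_{0\to t}\le CE^{-M}\ .
\]
\end{lm}

For a fixed integer $s\ge1$ we put
\[
\|X\|_*\doteq\|X\|_{s+\frac12\to s-\frac12}\ .
\]
If $X$ is symmetric, duality and interpolation give $\|X\|_{t+1\to t}\le\|X\|_*$ for $-s-\frac12\le t\le s-\frac12$.

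\begin{lm}\label{lm:stability}
Let $Y$ be unitary with $Y\D=\D$ and $Y^{-1}\Lambda Y=\Lambda+R$. If $\|R\|_*$ is small enough, depending only on $s$, then $\|Y^{\pm1}\|_{t\to t}\le1+C\|R\|_*$ for $|t|\le s+\frac12$.
\end{lm}
\begin{proof}
We expand $\|Y\psi\|^2_{s+1/2}=\langle\psi,(\Lambda+R)^{2s+1}\psi\rangle$. It differs from $\|\psi\|^2_{s+1/2}$ by at most $((1+\|R\|_*)^{2s+1}-1)\|\psi\|^2_{s+1/2}$. This proves the claim for $t=s+\frac12$. The other values follow by duality and interpolation.
\end{proof}

We shall need two known properties of the stress tensor. They hold in all charged sectors, see \cite{BMT,Segal} for the representations and \cite{Flanagan,FH} for the lower bound and the transformation law. Let $F$ be a smooth real function on $\R$ which is constant outside a compact set. Let $T_\pm(F)$ be the two chiral parts of the normal ordered energy density at time zero, smeared with $F$. Put $T=T_++T_-$, so that $T(1)=H$.
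\begin{itemize}
\item[(T1)] $T_\pm(F)$ maps $\D$ into $\D$, $\ad T_\pm(F)=\pm iT_\pm(F')$, and $T_\pm(F)$ is bounded below if $F>0$.
\item[(T2)] Let $\theta$ be an increasing diffeomorphism of $\R$ which agrees with a dilation outside a compact set. The map $\phi(0,x)\mapsto\phi(0,\theta(x))$, $\dot\phi(0,x)\mapsto\theta'(x)\dot\phi(0,\theta(x))$ is implemented by a unitary $\Gamma$ with $\Gamma\D=\D$, and $\Gamma H\Gamma^*=T(\theta'\circ\theta^{-1})+\mathrm{const}$.
\end{itemize}
The lower bound is usually stated for decaying $F$. The present form follows by multiplying $F$ with $\xi(\cdot/R)^2$, where $\xi$ is a cutoff function, and letting $R\to\infty$. By (T1), $T(F)$ and all its multiple commutators with $H$ are form bounded by $\Lambda$, so Lemma \ref{lm:calculus} applies to them with $p=1$.

\subsection{The regularized S-matrices}
Let $\rho\ge0$ be a smooth function of integral one, supported in $|x^0|+|x^1|\le1$. For $0<\epsilon\le1$ put $\rho_\epsilon=\epsilon^{-2}\rho(\cdot/\epsilon)$ and
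\[
V^\epsilon(x)=\wick{W(\beta\rho_\epsilon(\cdot-x))}\ .
\]
This is a unitary multiplied by a constant times $\epsilon^{-\alpha}$. For a complex coupling function $g$ let
\[
v_g(t)=\int dx^1\,\big(gV^\epsilon+\bar g\,V^{\epsilon*}\big)(t,x^1)\ ,\qquad \partial_tU_g(t,t')=iv_g(t)U_g(t,t')\ ,\quad U_g(t',t')=1\ .
\]
For real $g$ the interaction Lagrangian is $2g\,\wick{\cos\beta\phi}$. For $g\in C_c^\infty(\R^2)$ the regularized S-matrix is
\be\label{eq:S}
S_\epsilon(g)=\exp\Big(-i\sum_{k}c_k^\epsilon\int|g|^k\Big)\,U_g(\infty,-\infty)\ .
\ee
The sum runs over the finitely many even $k\ge2$ with $k(2-\alpha)\le2$. The real constants $c_k^\epsilon$ will be fixed in Section \ref{se:pert}. The interacting field is the bounded selfadjoint operator
\[
\Ob_g(f)=-iS_\epsilon(g)^{-1}\frac d{d\mu}S_\epsilon(g+\mu f)\Big|_{\mu=0}=\int dt\,U_g(t,-\infty)^*v_f(t)U_g(t,-\infty)+\text{a scalar}\ .
\]
The scalar comes from the phase in \eqref{eq:S} and involves $g$ only on $\supp f$. We often omit the index $\epsilon$.

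Three identities will be used repeatedly. First, time translation covariance gives
\be\label{eq:energy}
S(g)^{-1}\Lambda S(g)=\Lambda-\Ob_g(\dot g)\ .
\ee
More generally, a commutator with $H$ acts on $S(g)$ and $\Ob_g(f)$ by differentiating $f$ and $g$ in time. For fixed $\epsilon$ these commutators are therefore bounded operators, norm analytic in $g$, and their norms grow at most like a power of $1/\epsilon$. Second, if $g=g'$ after some time and $f$ is supported after that time, then
\be\label{eq:moller}
\Ob_g(f)=Y^{-1}\Ob_{g'}(f)Y\ ,\qquad Y=S(g')^{-1}S(g)\ .
\ee
Third, with $g^\ell(y)=\ell^{2-\alpha}g(\ell y)$,
\be\label{eq:scaling}
S_\epsilon(g)=\exp\Big(-i\sum_kd_k(\epsilon,\ell)\int|g^\ell|^k\Big)D_\ell S_{\epsilon/\ell}(g^\ell)D_\ell^*\ ,\qquad d_k(\epsilon,\ell)=\ell^{2-k(2-\alpha)}c_k^\epsilon-c_k^{\epsilon/\ell}\ .
\ee

The regularized model is causal up to very small errors. The next lemma is proved in the Appendix.

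\begin{lm}\label{lm:LR}
Let $f,g,g'$ be supported in a time interval of length $T$, with $|g|,|g'|\le\lambda$. Suppose that for every $x\in\supp f$ we have $g=g'$ on the set $\{y:\ y^0\le x^0,\ |y^1-x^1|\le x^0-y^0+d\}$. If $n=\lfloor d/3\epsilon\rfloor\ge1$, then
\[
\|\Ob_g(f)-\Ob_{g'}(f)\|\le C\epsilon^{-\alpha}\|f\|_{L^1}\big(CT\lambda\,\epsilon^{2-\alpha}/d\big)^n\ .
\]
\end{lm}

Suppose that $\supp g_1$ does not meet the causal past of $\supp g_3$. By the lemma, the generators of $\mu\mapsto S(g_1+g_2+\mu g_3)$ and of $\mu\mapsto S(g_2+\mu g_3)$ differ by an operator whose norm tends to zero with $\epsilon$. Hence
\be\label{eq:approxcausal}
\lim_{\epsilon\to0}\big\|S_\epsilon(g_1+g_2)^{-1}S_\epsilon(g_1+g_2+g_3)-S_\epsilon(g_2)^{-1}S_\epsilon(g_2+g_3)\big\|=0\ .
\ee

\subsection{Additivity of energy bounds}
The triangle inequality bounds a sum of $n$ operators, each bounded by $\Lambda$, by $n\Lambda$. If they are localized at different places, the factor $n$ disappears at high energy.

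\begin{lm}\label{lm:additivity}
Let $I$ be a compact interval. For $c=1,\dots,n$ let $X_c$ be a bounded selfadjoint operator, localized in the double cone over $I+c$, with $\|X_c\|_*\le1$. There are $C=C(I,s)$ and $E=E(I,s,n)$ such that
\[
\Big\|\Pi_E^\perp\sum_cX_c\,\Pi_E^\perp\Big\|_*\le C\ .
\]
\end{lm}
\begin{proof}
We may assume that $I$ is centered at $0$. Choose $\theta$ equal to the identity near $I$ and to $x\mapsto x/n$ for large $|x|$, such that $F=\theta'\circ\theta^{-1}$ satisfies $F\le1$ everywhere and $F\le1/n$ at distance more than $1$ from $I$. For this, let $\theta'$ drop quickly to $1/n$ outside $I$, and keep it slightly smaller until the graph of $\theta$ has met the line $x/n$.

Let $\Gamma_c$ be the translate by $c$ of the unitary in (T2), and let $A_c=\Gamma_c\Lambda\Gamma_c^*\ge1$. Since $\sum_cF(\cdot-c)\le|I|+4$, (T1) gives
\[
\sum_cA_c\le C_1\Lambda_n\ ,\qquad C_1=|I|+5\ ,\qquad \Lambda_n=\Lambda+b_n\ ,
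\]
for some constant $b_n\ge0$. The positive operators $B_c=\Lambda_n^{-1/2}A_c\Lambda_n^{-1/2}$ satisfy $\sum B_c\le C_1$. Hence $\sum B_c^m\le C_1^m$ for every integer $m\ge1$. By Lemma \ref{lm:calculus}, commuting a power of $\Lambda_n$ through $B_c$ produces an error which is lower by one power of $\Lambda$. Therefore $\Lambda_n^{-m/2}A_c^m\Lambda_n^{-m/2}-B_c^m$ is bounded from $\Hi^0$ to $\Hi^1$. For $E$ large, depending on $n$, it follows that
\be\label{eq:sumA}
\sum_c\|A_c^{m/2}\psi\|^2\le C\|\psi\|_{m/2}^2\ ,\qquad \psi\in\Pi_E^\perp\D\ ,\quad 1\le m\le2s+1\ ,
\ee
with $C$ independent of $n$.

Let $0\le l\le s$. Expanding the commutator gives $\|\ad^lX_c\|_{l+1/2\to-1/2}\le2^l$. The unitary $\Gamma_c$ commutes with small time translates of $X_c$, and hence with the form $\ad^lX_c$. Thus
\[
|\langle\psi',\ad^lX_c\,\psi\rangle|=|\langle\Gamma_c^*\psi',\ad^lX_c\,\Gamma_c^*\psi\rangle|\le2^l\|A_c^{1/2}\psi'\|\,\|A_c^{l+1/2}\psi\|\ .
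\]
Put $X=\Pi_E^\perp\sum X_c\Pi_E^\perp$. The Cauchy-Schwarz inequality in $c$ and \eqref{eq:sumA} give $\|\ad^lX\|_{l+1/2\to-1/2}\le C$. The claim follows from $\Lambda^sX=\sum_l\binom sl(\ad^lX)\Lambda^{s-l}$.
\end{proof}

\section{Renormalized perturbation theory}\label{se:pert}

Let $S_{\epsilon,n}(g_1,\dots,g_n)$ be the $n$-th Taylor coefficient of $S_\epsilon$ at $g=0$, regarded as a symmetric real multilinear map. We write $|g|_r$ for the $C^r$ norm.

\begin{proposition}\label{prop:pert}
There are real constants $c_k^\epsilon$, bounded for $\epsilon$ away from $0$, with the following properties.
\begin{itemize}
\item[(i)] For every $n$ and every compact set there is $p$ such that for all $l$ there are $r$ and $C$ with
\[
\|\ad^lS_{\epsilon,n}(g_1,\dots,g_n)\|_{p/2\to-p/2}\le C\prod_i|g_i|_r\ ,
\]
for all $\epsilon$ and all $g_i$ supported in that set. For fixed $g_i$ these forms converge in the same norm as $\epsilon\to0$.
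\item[(ii)] For fixed $\ell$ the numbers $d_k(\epsilon,\ell)$ are bounded, and they converge as $\epsilon\to0$.
\item[(iii)] The limits in (i) do not depend on $\rho$ or on the Lorentz frame used in the regularization, up to the addition of real constants to the $c_k^\epsilon$.
\end{itemize}
\end{proposition}
\begin{proof}
For $q\in\{\pm1\}^n$ let $V_q^\epsilon(x)=\wick{W(\beta\sum_iq_i\rho_\epsilon(\cdot-x_i))}$. By \eqref{eq:wick}, the term of order $n$ in $S_\epsilon(g)$ is
\be\label{eq:ordern}
\frac{i^n}{n!}\sum_q\int t_q^\epsilon(x)\,V_q^\epsilon(x)\prod_ig_{q_i}(x_i)\,dx\ ,\qquad g_+=g\ ,\quad g_-=\bar g\ .
\ee
Without counterterms,
\[
t_q^\epsilon(x)=\prod_{i<j}\exp\big(-\beta^2q_iq_j\,w_\epsilon^F(x_i-x_j)\big)\ .
\]
Here $w_\epsilon$ is $w$ smeared with $\rho_\epsilon$ in both variables, and $w_\epsilon^F(x)=w_\epsilon(\mathrm{sgn}(x^0)\,x)$. The counterterms add terms in which disjoint groups of $k$ points with total charge zero are replaced by a fixed multiple of $c_k^\epsilon$ times the $\delta$-function which makes these points equal. Such a group drops out of $V_q^\epsilon$ and of the factors which link it to other points. The kernels are translation invariant and even under $x\to-x$. We regard them also as distributions in the $2(n-1)$ relative coordinates.

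We prove by induction on $n$ that the $t_q^\epsilon$ form a bounded family of distributions which converges as $\epsilon\to0$. At the same time we prove that the $d_k$ with $k\le n$ satisfy (ii) and
\be\label{eq:dlog}
|d_k(\epsilon,2^{-m})|\le C(1+m)\ ,\qquad \epsilon\le2^{-m}\ .
\ee
This implies (i) at order $n$. Indeed, a bounded family of distributions has a uniform order on compact sets, and $V^\epsilon_q$ is controlled by Lemma \ref{lm:vertex} in the Appendix. Commutators with $H$ act in \eqref{eq:ordern} only on the test functions, so $p$ does not depend on $l$.

The case $n=1$ is trivial. Let $n\ge2$, and let $t'$ be $t_q^\epsilon$ with the counterterm of order $n$ left out. For $\epsilon$ away from $0$ it is a bounded family of measures.

\emph{Away from the total diagonal.} Near a configuration whose points are not all equal, we can split the indices into nonempty sets $J,J'$ so that no point of $J$ lies in the causal past of a point of $J'$. For small $\epsilon$ we have there $t'=u_0$, where
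\[
u_\eta=t_J^\epsilon\otimes t_{J'}^\epsilon\cdot\prod_{i\in J,\,j\in J'}\exp\big(-\beta^2q_iq_j\,w_\epsilon(x_i-x_j-i\eta e_0)\big)\ ,
\]
$e_0$ is the unit time vector, and $t^\epsilon_J$, $t^\epsilon_{J'}$ are the kernels of lower order. On compact sets the derivatives of order $a$ of the last factor are bounded by $C\eta^{-K-a}$ for $0<\eta\le1$, uniformly in $\epsilon$, and for $\eta>0$ they converge as $\epsilon\to0$. The kernel $t^\epsilon_J$ is annihilated by $\partial_J=\sum_{i\in J}\partial/\partial x_i^0$. Hence, for a test function $F$,
\[
\partial_\eta^M\langle u_\eta,F\rangle=\langle u_\eta,(i\partial_J)^MF\rangle=O(\eta^{-K'})\ ,
\]
with $K'$ independent of $M$. Taylor's formula about $\eta=1$, with $M>K'$, shows that $\langle u_0,F\rangle$ is bounded and converges.

\emph{Near the total diagonal.} Let $\chi$ be an even, permutation symmetric test function of the relative coordinates which equals $1$ near $0$. Choose $m_\epsilon$ with $\frac12<2^{m_\epsilon}\epsilon\le1$. Put $\chi_m=\chi-\chi(2\,\cdot)$ for $m<m_\epsilon$, and $\chi_{m_\epsilon}=\chi$. Since $w_\epsilon(\ell x)=w_{\epsilon/\ell}(x)-\frac1{2\pi}\log\ell$, scaling gives
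\be\label{eq:dyadic}
\langle t',F\rangle=\langle t',(1-\chi)F\rangle+\sum_{m=0}^{m_\epsilon}2^{-m\nu}\langle\tilde t_m,\chi_mF(2^{-m}\cdot)\rangle\ ,\qquad \nu=2(n-1)+\alpha(\bar q^{\,2}-n)\ ,
\ee
where $\bar q=\sum q_i$. Here $\tilde t_m$ is the kernel $t'$ for the cutoff $2^m\epsilon$, with its counterterms of order $k<n$ shifted by $d_k(\epsilon,2^{-m})$. By the first step and \eqref{eq:dlog}, the distributions $(1+m)^{-n}\chi_m\tilde t_m$ form a bounded family. For fixed $m$ they converge as $\epsilon\to0$.

If $\bar q\ne0$, then $\nu\ge(n-1)(2-\alpha)>0$. If $\bar q=0$, then $\nu=n(2-\alpha)-2$. Whenever $\nu>0$, \eqref{eq:dyadic} is bounded and converges by dominated convergence.

There remains the case $\bar q=0$, $n(2-\alpha)\le2$, in which a counterterm is available. We may take $F$ even. Then $F-F(0)\chi$ vanishes to second order at $0$, and inserting it in \eqref{eq:dyadic} improves $\nu$ to $n(2-\alpha)>0$. So $t'-\langle t',\chi\rangle\delta$ is bounded and converges. The number $\langle t',\chi\rangle$ is the same for all $q$ with $\bar q=0$. Consequently, if $S'_n$ is the term of order $n$ without its counterterm, there are complex numbers $a^\epsilon$ such that $S_n'-ia^\epsilon\int|g|^n$ is bounded and converges. By unitarity, $S_n'+S_n'^*$ is a sum of products of terms of lower order, so it is bounded and converges too. The same is then true of $\Im a^\epsilon$, and we put $c_n^\epsilon=\Re a^\epsilon$.

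For fixed $\ell$, comparing the terms of order $n$ in \eqref{eq:scaling} now gives (ii) for $d_n$. The bound \eqref{eq:dlog} follows by iterating
\[
d_n(\epsilon,\ell/2)=2^{n(2-\alpha)-2}d_n(\epsilon,\ell)+d_n(\epsilon/\ell,1/2)\ .
\]
This completes the induction.

Finally, away from the diagonal the limit of $t'$ is determined by the limits of lower order, in a way which refers neither to $\rho$ nor to the frame. In the limit of \eqref{eq:dyadic} only these values enter, after the subtraction of $F(0)\chi$ if there is one. So two regularizations which agree below order $n$ can differ at order $n$ only by a multiple of the counterterm. The multiple is real by unitarity. This proves (iii).
\end{proof}

\section{Smooth switching and bounds uniform in the cutoff}\label{se:RG}

We fix $s\ge1$ and an integer $N$ with
\be\label{eq:N}
N(2-\alpha)\ge s+4\ .
\ee
For an operator $X$ which depends on $g$, we denote by $X^\pt$ its Taylor polynomial of degree $N$ in $g$. Let $\Q=[-6,6]^2$.

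\begin{proposition}\label{prop:uniform}
There are $r$, $\kappa>0$, $A$ and $\lambda_0>0$ with the following property. Let $0<\epsilon\le1$, $0<\lambda\le\lambda_0$ and $E=\lambda^{-\kappa}$. If $f,g$ are smooth, supported in $\Q$, and satisfy $|f|_r\le1$ and $|g|_{r+1}\le\lambda$, then
\begin{align*}
&\mathrm{(a)}\qquad\|\Ob_g(f)\|_*\le A\ ,\\
&\mathrm{(b)}\qquad\|(\Ob_g(f)-\Ob_g(f)^\pt)\Pi_E\|_{0\to s-1/2}\le\lambda^N\ ,\\
&\mathrm{(c)}\qquad\|(S(g)^{\pm1}-(S(g)^{\pm1})^\pt)\Pi_E\|\le\lambda^N\ .
\end{align*}
\end{proposition}

We shall derive the statement for the cutoff $\epsilon$ from the statement for $\epsilon/L$, where $L\le\frac14$ is a small fixed number.

The constants are chosen in the following order. By Proposition \ref{prop:pert} and Lemma \ref{lm:calculus} there is $p\ge1$ such that the Taylor coefficients of degree at most $N$ of $\Ob_g(f)$ and of $S(g')^{-1}S(g)$ map $\Hi^{t+p}$ to $\Hi^t$ for all $t$, and so do their commutators with $H$. We put
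\[
\kappa=\frac1{2(s+1+4p)}\ .
\]
Only finitely many $t$ and finitely many commutators will be needed, and this fixes $r\ge2s$. Then we choose $L$, then $\epsilon_0\le L$ and two energies $E_1<E_2$, then $A\ge1$, and finally $\lambda_0$. Constants $C$ do not depend on $L,A,\lambda,\epsilon$. Constants $C_L$ may depend on $L$.

\subsection{The generator of the cocycle}
Let $h$ be a smooth function which vanishes on $(-\infty,-2]$ and equals $1$ on $[-1,\infty)$. The function $h_\tau(x)=h((x^0-\tau)/L)$ switches the interaction on shortly before the time $\tau$. We define
\[
Z(\tau,\sigma)=S(h_\tau g)^{-1}S(h_\sigma g)\ ,\qquad Y_\tau=Z(\tau,-7)=S(h_\tau g)^{-1}S(g)\ .
\]
Then $Z(\tau,\sigma)=Y_\tau Y_\sigma^{-1}$, $Y_{-7}=1$ and $Y_7=S(g)$. Moreover
\be\label{eq:cocycle}
\partial_\tau Z(\tau,\sigma)=iK_\tau Z(\tau,\sigma)\ ,\qquad K_\tau=\Ob_{h_\tau g}(\dot h_\tau g)\ .
\ee
The operator $K_\tau$ is the counterpart of the smoothed interaction $\mathcal K$ of \cite{BFP}.

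Put $|f|_{r,L}=\max_{|a|\le r}L^{|a|}\sup|\partial^af|$. We call $\Ob_{h_\tau g}(f)$ a \emph{layer field} if $|f|_{r,L}\le1$ and $f$ is supported in $\Q\cap\{-2L\le x^0-\tau\le L\}$. Thus $K_\tau$ is $C_L\lambda$ times a layer field.

We fix $\varphi\in C_c^\infty((-1,1))$ with $\sum_{c\in\mathbb Z}\varphi(\cdot-c)=1$, and a smooth $\zeta$ supported in $\Q$ with $\zeta=1$ on $[-5,5]^2$.

\begin{lm}\label{lm:layer}
Let $L$ be small, $\epsilon\le\epsilon_0(L)$ and $E\ge2$, and assume (a) and (b) for the cutoff $\epsilon/L$. There is $E_1=E_1(L)$ such that every layer field $X$ for the cutoff $\epsilon$ satisfies
\be\label{eq:layer}
\|X\|_*\le C_LA\ ,\qquad \|\Pi_{E_1}^\perp X\Pi_{E_1}^\perp\|_*\le CL^{3-\alpha}A\ ,\qquad \|(X-X^\pt)\Pi_{2E}\|_{0\to s-1/2}\le L^2\lambda^N\ .
\ee
\end{lm}
\begin{proof}
By translation invariance we may put $\tau=0$. We split $f$ into at most $C/L$ pieces $f_c=\varphi(x^1/L-c)f$, and set $g_c=\zeta(x^0/L,x^1/L-c)\,h_0g$.

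Lemma \ref{lm:LR} applies with $d=L$ to the difference $\mathcal E_c=\Ob_{h_0g}(f_c)-\Ob_{g_c}(f_c)$. For $\epsilon\le\epsilon_0(L)$ it gives
\[
\|\mathcal E_c\|\le C\epsilon^{-\alpha}(\lambda/2)^n\ ,\qquad n=\lfloor L/3\epsilon\rfloor\ge2N+2\ .
\]
In particular $\mathcal E_c^\pt=0$. We also have $\|\ad^{2s}\mathcal E_c\|\le C_L\epsilon^{-\alpha(2s+1)}$. The Landau-Kolmogorov inequality for the function $t\mapsto e^{itH}\mathcal E_ce^{-itH}$ then bounds $\|\ad^l\mathcal E_c\|$, $l\le s$, by $C_L\epsilon^{-C}(\lambda/2)^{n/2}$. After decreasing $\epsilon_0$ we obtain
\[
\|\mathcal E_c\|_{t\to t}\le L^4\lambda^{N+1}\ ,\qquad|t|\le s\ .
\]

By \eqref{eq:scaling}, $\Ob_{g_c}(f_c)=D_LX_cD_L^*+z_c$. Here $X_c$ is the interacting field for the cutoff $\epsilon/L$ with the functions $g_c^L$ and $f_c^L$. These are supported in the translate of $\Q$ by $c$ and satisfy
\[
|f_c^L|_r\le C_0L^{2-\alpha}\ ,\qquad |g_c^L|_{r+1}\le\lambda'\doteq C_0L^{2-\alpha}\lambda\ .
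\]
We take $L$ so small that $C_0L^{2-\alpha}\le1$. The scalar $z_c$ is bounded by $C_L$. It is a polynomial in $g$ of degree less than $N$, so it does not contribute to $X-X^\pt$.

Conjugation with $D_L$ replaces $\Lambda$ by $\Lambda_L=1+LH$, and $L\Lambda\le\Lambda_L\le\Lambda$. By (a), $\|X_c\|_*\le C_0L^{2-\alpha}A$. This gives the first estimate.

Each $X_c$ is localized in the double cone over $[-14,14]+c$, so Lemma \ref{lm:additivity} applies to their sum. On the spectral subspace $\Lambda\ge1/L$ we have $L\Lambda\le\Lambda_L\le2L\Lambda$. Replacing $\Lambda_L$ by $\Lambda$ in the norm $\|\cdot\|_*$ therefore gains a factor $CL$ there. For large $E_1$ the operators $X_c$ thus contribute at most $CL^{3-\alpha}A$ to the second estimate. The terms $\mathcal E_c$ and $z_c$ contribute at most $C_L/E_1\le L^{3-\alpha}$.

If $\Lambda\le2E$, then $\Lambda_L\le E\le\lambda'^{-\kappa}$. So (b) applies to each cell. Converting the norm of the target space costs at most $L^{-s}$. By \eqref{eq:N}, the left hand side of the third estimate is at most
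\[
CL^{-s-1}\lambda'^N+CL^3\lambda^{N+1}\le CL^3\lambda^N\le L^2\lambda^N
\]
for small $L$.
\end{proof}

\subsection{The induction on scales}
\begin{proof}[Proof of Proposition \ref{prop:uniform}]
For $\epsilon_0\le\epsilon\le1$, the operators $S(g)^{\pm1}$, $\Ob_g(f)$ and their commutators with $H$ are norm analytic in $g$, with bounds which depend only on $\epsilon_0$. So (a) holds for large $A$. The remainders in (b) and (c) are at most $C_L\lambda^{N+1}E^s\le C_L\lambda^{N+1/2}$, so these estimates hold for small $\lambda_0$. It remains to take $\epsilon<\epsilon_0$ and to assume the statement for $\epsilon/L$. Then \eqref{eq:layer} is available.

Let $f$ be supported in $\Q\cap\{x^0\ge\tau-2L\}$, with $|f|_{r,L}\le1$. We cut $f$ into time layers by means of $\varphi$ and use \eqref{eq:moller}. This gives
\be\label{eq:decomp}
\Ob_{h_\tau g}(f)=C\sum_\sigma Z(\tau,\sigma)X_\sigma Z(\sigma,\tau)\ ,
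\ee
where $\sigma$ takes at most $C/L$ values $\tau,\tau+L,\dots$ and the $X_\sigma$ are layer fields. The case $\tau=-7$ is a formula for $\Ob_g(f)$. Using \eqref{eq:energy} twice and then \eqref{eq:decomp}, we find
\be\label{eq:LambdaY}
\Lambda Y_\tau=Y_\tau\Lambda+\Ob_{h_\tau g}(\partial_0(h_\tau g))Y_\tau-Y_\tau\Ob_g(\dot g)=Y_\tau\Lambda+C_L\lambda\sum_\sigma Z(\tau,\sigma)X'_\sigma Y_\sigma\ .
\ee
The last sum again has at most $C/L$ terms, and the $X'_\sigma$ are layer fields.

\emph{Step 1. Stability.} Let $m$ be the supremum of $\|Y_\tau^{\pm1}\|_{t\to t}$ over $\tau$ and $|t|\le s+\frac12$. By \eqref{eq:LambdaY}, $Y_\tau^{-1}\Lambda Y_\tau=\Lambda+R$ with $\|R\|_*\le C_LA\lambda m^2$. For small $\lambda_0$, Lemma \ref{lm:stability} shows that $m\le3$ implies $m\le2$. Now replace $g$ by $\mu g$, $0\le\mu\le1$. At fixed $\epsilon$ the number $m$ is finite and continuous in $\mu$, and it equals $1$ for $\mu=0$. Hence $m\le2$.

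\emph{Step 2. The remainder of the cocycle.} Let $\psi$ be a unit vector in the range of $\Pi_E$. Consider vectors $\Phi=P\psi$, where $P$ is a product of at most four factors. Each factor is either $\Lambda$ or a Taylor coefficient of some $Z(\tau,\sigma)$ or of a layer field. If $P$ has degree $n$ in $g$, the choice of $\kappa$ and Lemma \ref{lm:calculus} give
\be\label{eq:pertvector}
\|\Phi\|_{s+1}\le C_L\lambda^{n-1/2}\ ,\qquad \|\Pi_{2E}^\perp\Phi\|_{s+1+p}\le C_L\lambda^{N+1}\ .
\ee
The first bound shows that terms of degree larger than $N$ can be dropped at the cost $C_L\lambda^{N+1/2}$. The second, together with \eqref{eq:layer}, shows that for a layer field $X$ and a sum $\Phi$ of such vectors
\be\label{eq:layerrem}
\|(X-X^\pt)\Phi\|_{s-1/2}\le L^2\lambda^N\|\Phi\|+C_LA\lambda^{N+1}\ .
\ee
From \eqref{eq:cocycle} we obtain Duhamel's formula
\[
Z(\tau,\sigma)-Z(\tau,\sigma)^\pt=i\int_\sigma^\tau d\tau'\,Z(\tau,\tau')\Big(K_{\tau'}Z(\tau',\sigma)^\pt-\big(K_{\tau'}Z(\tau',\sigma)\big)^\pt\Big)\ .
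\]
We apply it to a vector $\Phi$ with at most two factors. Since $K_{\tau'}$ is $C_L\lambda$ times a layer field, Step 1, \eqref{eq:pertvector} and \eqref{eq:layerrem} give
\be\label{eq:Zrem}
\|(Z(\tau,\sigma)-Z(\tau,\sigma)^\pt)\Phi\|_{s-1/2}\le C_LA\lambda^{N+1/2}\ .
\ee
For $\Phi=\psi$ and $(\tau,\sigma)=(\pm7,\mp7)$ this proves (c), if $\lambda_0$ is small.

\emph{Step 3. Proof of (b).} We need the remainder of $Y_\tau$ in a stronger norm. Let
\[
\vartheta=\sup_\tau\|(Y_\tau-Y_\tau^\pt)\psi\|_{s+1/2}\ ,
\]
which is finite at fixed $\epsilon$. Let $Z=Z(\tau,\sigma)$ and $Y=Y_\sigma$, and let $X$ be a layer field. Up to an error $C_L\lambda^{N+1/2}$, the vector $(ZXY-(ZXY)^\pt)\psi$ equals
\[
ZX(Y-Y^\pt)\psi+Z(X-X^\pt)Y^\pt\psi+(Z-Z^\pt)X^\pt Y^\pt\psi\ .
\]
We have $\|Y^\pt\psi\|\le1+C_L\lambda^{1/2}\le2$. Step 1, \eqref{eq:layer}, \eqref{eq:layerrem} and \eqref{eq:Zrem} therefore give
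\be\label{eq:triple}
\|(ZXY-(ZXY)^\pt)\psi\|_{s-1/2}\le C_LA\,\vartheta+8L^2\lambda^N+C_LA\lambda^{N+1/2}\ .
\ee
Now subtract from \eqref{eq:LambdaY} its Taylor polynomial and apply the result to $\psi$. By \eqref{eq:Zrem} with $\Phi=\Lambda\psi$, and by \eqref{eq:triple},
\[
\vartheta\le C_LA\lambda^{N+1/2}+C_LA\lambda\,\vartheta\ .
\]
Hence $\vartheta\le C_LA\lambda^{N+1/2}$ for small $\lambda_0$. Finally we sum \eqref{eq:triple} over the $C/L$ terms of \eqref{eq:decomp} with $\tau=-7$. The left hand side of (b) is then at most
\[
CL\lambda^N+C_LA^2\lambda^{N+1/2}\ .
\]
This is less than $\lambda^N$ if first $L$ and then $\lambda_0$ are small.

\emph{Step 4. Proof of (a).} Write $\Ob=\Ob_g(f)=C\sum Y_\sigma^{-1}X_\sigma Y_\sigma$. By Step 1 and \eqref{eq:layer}, the blocks $\Pi_{E_1}^\perp X_\sigma\Pi_{E_1}^\perp$ contribute to $\|\Ob\|_*$ at most
\[
\frac CL\cdot L^{3-\alpha}A=CL^{2-\alpha}A\le\frac A4
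\]
for small $L$. The other blocks contain a factor $\Pi_{E_1}$. Since $Y_\sigma^{\pm1}$ is bounded by $2$ on both $\Hi^{s-1/2}$ and $\Hi^{s+1/2}$,
\[
\|\Pi_{E_1}Y_\sigma\Pi_{E_2}^\perp\|_{s+1/2\to s+1/2}\le\frac{2E_1}{E_2}\ ,\qquad \|\Pi_{E_2}^\perp Y_\sigma^{-1}\Pi_{E_1}\|_{s-1/2\to s-1/2}\le\frac{2E_1}{E_2}\ .
\]
These blocks therefore contribute at most $C_LAE_1/E_2$ to $\|\Pi_{E_2}^\perp\Ob\Pi_{E_2}^\perp\|_*$. We choose $E_2$, independently of $A$, so that
\[
\|\Pi_{E_2}^\perp\Ob\,\Pi_{E_2}^\perp\|_*\le A/2\ .
\]
For small $\lambda_0$ we have $E\ge E_2$. Then (b), which is already proved for the cutoff $\epsilon$, and Proposition \ref{prop:pert} give
\[
\|\Ob\,\Pi_{E_2}\|_{0\to s-1/2}\le CE_2^{s+p}\ .
\]
Since $\Ob$ is selfadjoint, also $\|\Pi_{E_2}\Ob\|_*\le CE_2^{2s+p}$. Altogether $\|\Ob\|_*\le A/2+CE_2^{2s+p}$. The last term does not depend on $A$, so (a) holds if $A$ was chosen large enough.
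\end{proof}

By (a), \eqref{eq:energy} and Lemma \ref{lm:stability} we have, after decreasing $\lambda_0$,
\be\label{eq:Sstable}
\|S_\epsilon(g)^{\pm1}\|_{s+1/2\to s+1/2}\le1+CA\lambda\ ,
\ee
uniformly in $\epsilon$, for $g$ as in Proposition \ref{prop:uniform}.

\section{Removal of the cutoff}\label{se:limit}
\subsection{The local S-matrices}

\begin{thm}\label{thm:main}
Let $0<\beta^2<8\pi$. For every complex $g\in C_c^\infty(\R^2)$ the operators $S_\epsilon(g)$ converge strongly, as $\epsilon\to0$, to a unitary $S(g)$ on $\Hi$. The limits have the following properties.
\begin{itemize}
\item[(i)] $S(g)$ is localized in every neighborhood of $\supp g$. If $\supp g_1$ does not meet the causal past of $\supp g_3$, then for every $g_2$
\[
S(g_1+g_2+g_3)=S(g_1+g_2)S(g_2)^{-1}S(g_2+g_3)\ .
\]
\item[(ii)] $S(g)\D=\D$. For $\psi\in\D$ and every $n$,
\[
S(\mu g)\psi=\sum_{l\le n}\mu^lS_l(g)\psi+O(\mu^{n+1})\qquad(\mu\to0)\ ,
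\]
where $\sum S_l(g)$ is the renormalized perturbation series of Proposition \ref{prop:pert}.
\item[(iii)] $S$ is translation covariant. It is Lorentz covariant, and independent of $\rho$, up to phases $\exp(i\sum_ke_k\int|g|^k)$ with real constants $e_k$ and $k$ as in \eqref{eq:S}.
\end{itemize}
\end{thm}
\begin{proof}
\emph{Decomposition into cells.} Let $L$ now be any small number. For $c\in\mathbb Z^2$ put $g_c=\varphi(x^0/L-c^0)\varphi(x^1/L-c^1)g$. We enumerate the nonzero $g_c$ so that $c^0$ does not increase, and let $g_c'$ be the sum of those which precede $g_c$. Then
\[
S_\epsilon(g)=\prod_cS_\epsilon(g_c')^{-1}S_\epsilon(g_c'+g_c)\ ,
\]
with the factors ordered from left to right. The support of $g_c'$ meets the past of $\supp g_c$ only inside $Lc+L[-3,3]^2$. By \eqref{eq:approxcausal} we may therefore replace $g_c'$ by $\zeta(x/L-c)g_c'$, with an error which tends to zero in norm. Up to such an error,
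\be\label{eq:cells}
S_\epsilon(g)=\prod_iS_\epsilon(g_i)^{\pm1}\ ,\qquad |g_i^L|_{r+1}\le C_1L^{2-\alpha}|g|_{r+1}\ ,
\ee
where each $g_i^L$ is supported in a translate of $\Q$. If $\supp g\subset\Q$, there are at most $CL^{-2}$ factors.

\emph{Small couplings.} We use Proposition \ref{prop:uniform} twice. First we take $s=1$ and some $N_0$ with $N_0(2-\alpha)\ge5$, and obtain an exponent $\kappa_0$. Then we take $s$ so large that $a=s+\frac12$ satisfies $a\kappa_0\ge N_0$. Let $r$ be large enough for both applications. Define
\[
\Delta(\lambda)=\sup_g\ \limsup_{\epsilon,\epsilon'\to0}\ \max_\pm\|S_\epsilon(g)^{\pm1}-S_{\epsilon'}(g)^{\pm1}\|_{a\to0}\ ,
\]
where $g$ is supported in $\Q$ and $|g|_{r+1}\le\lambda$.

We split a vector at the energy $E=\lambda^{-\kappa_0}$. On the range of $\Pi_E$ we use (c) and the convergence of the Taylor coefficients. On the complement we use unitarity and $\|\Pi_E^\perp\psi\|\le\lambda^{N_0}\|\psi\|_a$. This gives
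\be\label{eq:Delta0}
\Delta(\lambda)\le4\lambda^{N_0}
\ee
for small $\lambda$.

Next we compare the products \eqref{eq:cells} for $\epsilon$ and $\epsilon'$, exchanging one factor at a time. The factors to the left of the exchanged one are unitary. By \eqref{eq:scaling} and \eqref{eq:Sstable}, those to its right multiply the norm $\|\Lambda_L^a\psi\|\le\|\psi\|_a$ by at most $(1+CA\lambda)^{CL^{-2}}$. This is at most $2$ if $\lambda\le\lambda_1(L)$. The phases in \eqref{eq:scaling} converge. Hence
\be\label{eq:Delta1}
\Delta(\lambda)\le CL^{-2}\Delta(C_1L^{2-\alpha}\lambda)\ ,\qquad\lambda\le\lambda_1(L)\ .
\ee
Choose $L$ with $C_1L^{2-\alpha}<1$ and $CL^{-2}(C_1L^{2-\alpha})^{N_0}<1$. Iterating \eqref{eq:Delta1} and using \eqref{eq:Delta0}, we find $\Delta(\lambda_1)=0$. So $S_\epsilon(g)$ and its inverse converge strongly if $\supp g\subset\Q$ and $|g|_{r+1}\le\lambda_1$.

\emph{Arbitrary couplings.} For a general $g$ we use \eqref{eq:cells} with cells so small that all $|g_i^L|_{r+1}\le\lambda_1$. Every factor and its inverse converge strongly. Hence the product converges to a unitary $S(g)$.

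\emph{Properties of the limit.} Localization is inherited from $S_\epsilon(g)$, and causal factorization follows from \eqref{eq:approxcausal}. This proves (i).

For any $s$, the factors in \eqref{eq:cells} and their inverses are bounded on $\Hi^{s+1/2}$, uniformly in $\epsilon$, once the cells are small enough. Hence $S(g)\D=\D$. For the expansion in (ii) we may assume $\supp g\subset\Q$, by \eqref{eq:scaling}. It then follows from (c) with $N>n$, since $\|\Pi_E^\perp\psi\|_t$ decreases faster than any power of $E$.

Translation covariance holds for every $\epsilon$. Let $S'$ be the limit obtained with another mollifier or in another Lorentz frame. By Proposition \ref{prop:pert}(iii) we can multiply $S'$ by a phase of the stated form so that it has the same perturbation series as $S$. The two families then obey the same scaling law, and both satisfy \eqref{eq:cells} exactly. The Hamiltonians of two frames commute and are bounded by multiples of each other. After a fixed dilation, (c) therefore applies to both families and gives
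\[
\|S(g)^{\pm1}-S'(g)^{\pm1}\|_{a\to0}\le C\lambda^{N_0}\ .
\]
The derivation of \eqref{eq:Delta1} used \eqref{eq:Sstable} for only one of the two products, so it applies to this difference as well. Thus $S'=S$ for small couplings, and by \eqref{eq:cells} for all couplings.
\end{proof}

Theorem \ref{thm:main} supplies the input of the algebraic adiabatic limit \cite{BF00,BF20}. Let $z$ be any constant and $O$ a double cone, and choose $g$ equal to $z$ near the closure of $O$. Consider the von Neumann algebra generated by the relative S-matrices $S(g)^{-1}S(g+f)$ with $\supp f\subset O$. By (i), algebras of spacelike separated regions commute, and a change of $g$ outside $O$ acts by a unitary conjugation. The phases in (iii) do not affect the algebras. The inductive limit is thus a Poincar\'e covariant Haag-Kastler net for the interaction $2z\,\wick{\cos\beta\phi}$, for every real $z$ and every $\beta^2<8\pi$.

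\subsection{The interacting time evolution}
We finally return to the setting of \cite{BFP}, a static interaction of compact spatial support. Let $g(x)=\gamma(x^1)$ with $\gamma\in C_c^\infty(\R)$, and put
\[
H_\epsilon=H-v_g(0)+\sum_kc_k^\epsilon\int|\gamma|^k\ ,\qquad M_\epsilon=U_{h_0g}(0,-\infty)\ .
\]
Here $H_\epsilon$ is the regularized Hamiltonian with its vacuum energy counterterms. The unitary $M_\epsilon$ switches the interaction on during the interval $[-2L,-L]$.

\begin{thm}\label{thm:ham}
Let $0<\beta^2<8\pi$, and let $L$ be sufficiently small, depending on $\gamma$. Then $M_\epsilon^*H_\epsilon M_\epsilon$ converges in the strong resolvent sense to a selfadjoint operator $H_\gamma$. For some constant $C_\gamma$ we have, as forms,
\[
\tfrac12H-C_\gamma\le H_\gamma\le\tfrac32H+C_\gamma\ .
\]
\end{thm}
\begin{proof}
We switch $g$ off smoothly after a late time. The cocycle $Z(\tau,0)$ does not depend on how this is done, and the definitions give
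\[
Z(\tau,0)=e^{i\tau H}M_\epsilon^*e^{-i\tau H_\epsilon}M_\epsilon\ .
\]
By Theorem \ref{thm:main}, the unitary groups generated by $M_\epsilon^*H_\epsilon M_\epsilon$ converge strongly, for each $\tau$, to a unitary group. This group is weakly measurable on a separable space and hence strongly continuous. The convergence of the resolvents follows by Laplace transformation.

By \eqref{eq:cocycle}, $M_\epsilon^*H_\epsilon M_\epsilon=H-K_0$. We take $s=1$ and $C_0L^{2-\alpha}|\gamma|_{r+1}\le\lambda_0$. For small $\epsilon$ the proof of the first two estimates in \eqref{eq:layer} then applies to $K_0$, because the constant in Lemma \ref{lm:additivity} does not depend on the number of cells. Since $|\dot h_0g|_{r,L}\le C|\gamma|_r/L$, we get $\|K_0\|_*\le C_\gamma$ and
\[
\|\Pi_{E_1}^\perp K_0\Pi_{E_1}^\perp\|_*\le CL^{2-\alpha}A|\gamma|_r\le\tfrac14
\]
for small $L$. The remaining blocks of $K_0$ are bounded as forms by $C_\gamma\|\psi\|\|\psi\|_{1/2}$. Hence $\pm K_0\le\frac12H+C_\gamma$, uniformly in small $\epsilon$. The resulting inequalities for $H-K_0$ are equivalent to inequalities between resolvents, and so they pass to the limit.
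\end{proof}

\appendix
\section{}
\subsection{Commutator estimates}
\begin{proof}[Proof of Lemma \ref{lm:calculus}]
Let $P,P'$ be spectral projections of $H$ for bounded intervals at distance $d>0$. Solving the equation $[H,P'XP]=P'(\ad X)P$ by a Laplace integral gives
\[
\|P'XP\|\le d^{-1}\|P'(\ad X)P\|\ .
\]
Iterating this, and cutting the range of $\Pi_{2E}^\perp$ into dyadic shells, proves the third estimate.

Let $P_m$ belong to $2^m\le\Lambda<2^{m+1}$. In the same way, $\|P_mXP_{m'}\|\le C2^{(p-l_0)\max(m,m')}$ for $|m-m'|\ge2$. These blocks are summable in the first two estimates if $l_0$ is large. For $|m-m'|\le1$ we have $\|P_mXP_{m'}\|\le C2^{pm}$, and almost orthogonality proves the first estimate. On such a block $\Lambda^u$ agrees with $2^{mu}F(2^{-m}\Lambda)$ for a fixed test function $F$. The Fourier representation of $F$ gives
\[
\|P_m[\Lambda^u,X]P_{m'}\|\le C2^{m(u-1)}\|P_m(\ad X)P_{m'}\|\ ,
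\]
which proves the second estimate.
\end{proof}

\subsection{Energy bounds for normal ordered exponentials}
The following bounds are of the type studied in \cite{FHe}.

\begin{lm}\label{lm:vertex}
For all $n$ and $r$ there is $p$ such that $x\mapsto V_q^\epsilon(x)$, $q\in\{\pm1\}^n$, is a $C^r$ function with values in the bounded operators from $\Hi^p$ to $\Hi^{-p}$. On compact sets it is bounded in $C^r$, uniformly in $\epsilon$, and it converges in $C^r$ as $\epsilon\to0$.
\end{lm}
\begin{proof}
In every sector $H=\int|k|\,b^*(k)b(k)\,dk$, where the $b(k)$ are the annihilation operators of the current $\partial\phi$. Put $f_j(k)=i\hat j(|k|,k)/\sqrt{4\pi|k|}$. If $\int j=\int j_1$, then \eqref{eq:wick} gives the identity of forms
\[
\wick{W(j)}=e^{b^*(f)}\,\wick{W(j_1)}\,e^{-b(f)}\ ,\qquad f=f_{j-j_1}\ .
\]
The operator $b(f)$ maps the range of $\Pi_E$ into itself, and
\[
\|b(f)\Pi_E\|^2\le E\int_{|k|\le E}|f(k)|^2\frac{dk}{|k|}\ .
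\]

Let $j=\beta\sum q_i\rho_\epsilon(\cdot-x_i)$, and let $j_1$ be the same function with $\epsilon$ replaced by $\max(\epsilon,1/E)$. Then $|f(k)|\le C|k|^{1/2}/E$, so $\|b(f)\Pi_E\|\le C$. Furthermore $w(j_1,j_1)\le C(1+\log E)$, so $\|\wick{W(j_1)}\|\le CE^K$ for some $K$.

Now we differentiate in $x$, keeping $j_1$ fixed. This produces factors $b(\partial^af_j)$ on the right and $b^*(\partial^af_j)$ on the left, with $|a|\ge1$ and $|\partial^af_j(k)|\le C|k|^{|a|-1/2}$. On the range of $\Pi_E$ each is bounded by $CE^{|a|}$. Hence
\[
\|\Pi_E\,\partial^aV_q^\epsilon(x)\,\Pi_E\|\le CE^{K+|a|}\ .
\]
For fixed $E$ the same representation shows convergence as $\epsilon\to0$, uniformly on compact sets. Summation over dyadic energy shells proves the lemma.
\end{proof}

\subsection{Propagation in the regularized model}
\begin{proof}[Proof of Lemma \ref{lm:LR}]
The scalar parts of $\Ob_g(f)$ and $\Ob_{g'}(f)$ agree. Fix $x\in\supp f$. For a bounded coupling $\tilde g$ and $t\le x^0$ let
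\[
B_{\tilde g}(t)=U_{\tilde g}(x^0,t)^*\,V^\epsilon(x)\,U_{\tilde g}(x^0,t)\ ,\qquad\text{so that}\qquad \partial_tB_{\tilde g}=i[v_{\tilde g},B_{\tilde g}]\ .
\]
Let $R_k=\{y:\ y^0\le x^0,\ |y^1-x^1|\le x^0-y^0+3k\epsilon\}$. We write $B_k$ and $v_k$ for the operators which belong to the coupling $g1_{R_k}$. The operator $B_k(t)$ is built from the $V^\epsilon(y)$ with $y\in R_k$ and $y^0\ge t$. It therefore commutes with $V^\epsilon(z)$ and its adjoint whenever $z^0=t$ and $z\notin R_{k+1}$.

Let $\delta_k(t)$ be the supremum of $\|B_{\tilde g}(t)-B_k(t)\|$ over all $\tilde g$ with $|\tilde g|\le\lambda$ which agree with $g$ on $R_k$. Duhamel's formula gives
\[
\|B_{\tilde g}(t)-B_k(t)\|\le\int_t^{x^0}\|[v_{\tilde g}-v_k,B_k](t')\|\,dt'\ .
\]
The part of $v_{\tilde g}-v_k$ outside $R_{k+1}$ commutes with $B_k$. The part in $R_{k+1}\setminus R_k$ has norm at most $C\lambda\epsilon^{1-\alpha}$ and commutes with $B_{k-1}$. Hence
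\[
\delta_k(t)\le C\lambda\epsilon^{1-\alpha}\int_t^{x^0}\delta_{k-1}(t')\,dt'\ ,\qquad\delta_0\le C\epsilon^{-\alpha}\ .
\]
On the time interval in question this gives $\delta_n\le C\epsilon^{-\alpha}(CT\lambda\epsilon^{1-\alpha})^n/n!$. Since $g=g'$ on $R_n$ and $n\ge d/6\epsilon$, the claim follows by integrating against $f$.
\end{proof}

\end{document}
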